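# A negative answer to Sambarino's question on Borel Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sambarino asked whether every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ is virtually free or virtually a surface group. We show that it need not be. For every closed orientable surface $S$ of genus at least two, $\pi_1(S)*\mathbb Z$ is a Borel Anosov subgroup of $\mathrm{SL}(7,\mathbb R)$, and also of $\mathrm{SL}(15,\mathbb R)$. Seven was the smallest dimension left open.

## 1. Introduction

Let $\Gamma$ be finitely generated. A representation $\rho:\Gamma\to\mathrm{SL}(d,\mathbb R)$ is *$k$-Anosov* if there are $c,C>0$ such that its singular values satisfy
$$\log\frac{\sigma_k(\rho(\gamma))}{\sigma_{k+1}(\rho(\gamma))}\ge c|\gamma|-C\qquad(\gamma\in\Gamma).$$
It is *Borel Anosov* if this holds for all $1\le k<d$. In that case $\Gamma$ is hyperbolic, and there is a continuous equivariant limit map $\xi$ from $\partial\Gamma$ to complete flags which sends distinct points to transverse flags [L, GW, KLP, BPS].

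**Question** (Sambarino; see [CT, §7]). Is every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ virtually free or virtually a surface group?

The positive answer is stated as a conjecture in [DFWZ, Remark 1.8].

### Previous results

The answer is yes in the following cases:

- $d=3,4$, by Canary–Tsouvalas [CT];
- $d\equiv2\pmod4$, by Tsouvalas [T];
- $d\equiv2,3,4,5,6\pmod8$, by Dey [D], where the case $d=5$ uses a computer check;
- subgroups of $\mathrm{Sp}(2n,\mathbb R)$, by Dey–Greenberg–Riestenberg [DGR] and Pozzetti–Tsouvalas [PT].

In the remaining dimensions $d\equiv0,\pm1\pmod 8$, Evans–Riestenberg [ER] constructed higher-dimensional spheres of pairwise transverse flags. This shows that the known obstruction disappears there. Their spheres were not realized as limit sets, and the question remained open in all these dimensions.

### New results

Let $S$ be a closed orientable surface of genus at least two, and put $\Gamma=\pi_1(S)$. Let $G\subset\mathrm{SO}(3,4)\subset\mathrm{SL}(7,\mathbb R)$ be the split real group of type $G_2$.

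**Theorem A.** *For $d=7$ and $d=15$, there are a Borel Anosov representation $\rho:\Gamma\to\mathrm{SL}(d,\mathbb R)$ and a complete flag transverse to every flag in the limit set of $\rho$. For $d=7$, the representation takes values in $G$.*

**Theorem B.** *For $d=7$ and $d=15$, the group $\Gamma*\mathbb Z$ is isomorphic to a Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$. So is every free product of finitely many closed orientable hyperbolic surface groups and infinite cyclic groups. For $d=7$, these subgroups can be taken in $G$.*

The group $\Gamma*\mathbb Z$ contains a closed surface group and has infinitely many ends. It is therefore neither virtually free nor virtually a surface group, so Sambarino's question has a negative answer. We do not decide the other dimensions $d\equiv0,\pm1\pmod8$, or whether one-ended counterexamples exist.

### Method and credits

Part of our argument resembles an idea of Stecker–Treib [ST, §4]: lift the limit map to *oriented* flags, where the relative position of two distinct limit points is a constant, the transversality type. We use orientations twice.

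First, we deform a Fuchsian representation into $\mathrm{SO}(1,2)\subset\mathrm{SU}(1,2)\subset G$, whose top eigenvalue is double. The first-order term of the deformation preserves a quadrant of oriented lines in the top eigenspace. The second-order term maps this quadrant strictly into itself. This opens the missing gap and orients the limit lines.

Second, the transversality type says that any two distinct oriented limit lines have positive inner product. This makes the search for a transverse isotropic line a convex problem, which we solve by an argument of Kirszbraun–Valentine type [V].

The positivity of the second-order term is the computation behind the convexity of length functions along Weil–Petersson geodesics [Wp, Wf]. Yao–Zhang [YZ] used a second variation to construct non-Hitchin Borel Anosov surface groups in $\mathrm{SL}(3k,\mathbb R)$; see [BD, H] for constructions of Anosov surface groups using Higgs bundles. What is new about our surface groups is the transverse flag. The transverse spheres of [ER] suggested working in $G_2$. Dey [D] observed that a statement like Theorem A would give a counterexample through a combination theorem.

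## 2. Preliminaries

### 2.1. Dominated splittings

Fix a hyperbolic metric on $S$. Let $\psi_t$ be the geodesic flow on $T^1S$ **run backwards**. A prime denotes differentiation along $\psi_t$.

Parallel transport lifts $\psi_t$ to any flat bundle. A *dominated splitting of index $k$* is a continuous invariant splitting $U\oplus U^c$, with $U$ of rank $k$, such that
$$|\psi_ty^c|\le Ce^{-ct}|\psi_ty|$$
for some $c,C>0$, all $t\ge0$, and all unit vectors $y\in U$, $y^c\in U^c$ in the same fibre. We use the following standard facts; see [BPS, §§2, 4], [BG] and [CP].

**(D1)** A representation of $\Gamma$ is $k$-Anosov if and only if its flat bundle has a dominated splitting of index $k$. The fibre of $U$ at $v\in T^1\mathbb H^2$ is then $\xi^k(v^+)$, where $v^+$ is the forward endpoint of $v$.

**(D2)** In a trivialized bundle, let $\mathcal C$ be the cone $\{Q\ge0\}$ of a nondegenerate quadratic form with $k$ positive directions. For $k=1$, we also allow the union of a closed orthant and its negative. If some $\psi_t$ with $t>0$ maps $\mathcal C\setminus\{0\}$ into the interior of $\mathcal C$ in every fibre, then there is a dominated splitting of index $k$ with $U\subset\mathcal C$.

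**(D3)** Dominated splittings persist and vary continuously under uniformly small perturbations of the generator of the linear flow.

If the dominant bundle $U$ itself has a dominated splitting of index $j$, then so does the whole bundle.

### 2.2. A model of $G_2$

Let $E=\mathbb R^3$, with basis $e_0,e_1,e_2$ and form $\langle a,b\rangle=a_0b_0-a_1b_1-a_2b_2$. Define a cross product by $\langle a\times b,c\rangle=\det(a,b,c)$. Then
$$e_0\times e_1=-e_2,\qquad e_1\times e_2=e_0,\qquad e_2\times e_0=-e_1,$$
$$a\times(b\times c)=\langle a,c\rangle b-\langle a,b\rangle c.$$
Extend both operations complex bilinearly to $E_{\mathbb C}$.

On the real vector space $V=E_{\mathbb C}\oplus\mathbb R$, with elements $(z,r)$, put
$$B((z_1,r_1),(z_2,r_2))=\operatorname{Re}\langle z_1,\bar z_2\rangle+r_1r_2,\qquad \Phi=\operatorname{Re}\det+\,dr\wedge\omega,$$
where $\omega(z_1,z_2)=\operatorname{Im}\langle\bar z_1,z_2\rangle$. The form $B$ has signature $(3,4)$, and $\Phi$ is the standard $G_2$ three-form in this signature. The group $G$ is the stabilizer of $B$ and $\Phi$. It contains $\mathrm{SU}(1,2)$. Denote its Lie algebra by $\mathfrak g$.

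We recall its standard structure; see [BH, ER]. There is a basis $f_1,\dots,f_7$ of $V$ with $B(f_i,f_j)\ne0$ exactly when $i+j=8$, in which a Borel subgroup of $G$ is upper triangular and a Cartan subspace $\mathfrak a$ consists of the matrices
$$\operatorname{diag}(\mu+\nu,\ \mu,\ \nu,\ 0,\ -\nu,\ -\mu,\ -\mu-\nu).\tag{1}$$
The closed positive chamber is $\mu\ge\nu\ge0$.

A *$G$-flag* is a $G$-translate of the coordinate flag. Such a flag satisfies $F^{7-k}=(F^k)^\perp$. The group $G$ acts transitively on isotropic lines. A line contained in a plane $P$ extends, together with $P$, to a $G$-flag exactly when $P$ is isotropic and $\Phi(P,P,\cdot)=0$.

We need three consequences.

**(G1)** A $1$-Anosov and $2$-Anosov representation into $G$ is Borel Anosov in $\mathrm{SL}(7,\mathbb R)$, and its limit flags are $G$-flags. This follows from the Cartan decomposition of $G$, since every consecutive gap in (1) equals one of the first two.

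**(G2)** Two $G$-flags are transverse if $B$ pairs their lines nondegenerately and pairs their planes nondegenerately. Indeed, by the Bruhat decomposition we may take the flags to be the coordinate flag and its image under a Weyl group element $w$. The conditions force $w$ to negate $\mu+\nu$ and $\mu$. Thus $w=-1$ on $\mathfrak a$, and $w$ reverses the order of the lines $\mathbb Rf_i$.

**(G3)** If $0\ne z\in E_{\mathbb C}$ and $\langle z,\bar z\rangle=0$, then $\mathbb Rz\subset\mathbb Cz$ extends to a $G$-flag. Indeed, $\mathbb Cz$ is isotropic and $\Phi(z,iz,\cdot)=\langle z,\bar z\rangle\,dr=0$.

### 2.3. A commutator identity

For $a\in E$ and $w\in E_{\mathbb C}$, define
$$L_a(z,r)=(a\times z,\,0),\qquad M_w(z,r)=\bigl(i\,\bar w\times\bar z+2rw,\ -2\operatorname{Re}\langle z,\bar w\rangle\bigr),$$
$$X_a=M_a,\qquad Y_a=3L_a+2M_{ia}.$$
The $L_a$ form $\mathfrak{so}(1,2)$. The maps $a\mapsto X_a$ and $a\mapsto Y_a$ are $\mathrm{SO}_0(1,2)$-equivariant, so $[L_a,X_b]=X_{a\times b}$ and $[L_a,Y_b]=Y_{a\times b}$.

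**Lemma 1.** *We have $\mathfrak g=\mathfrak{su}(1,2)\oplus\{M_w:w\in E_{\mathbb C}\}$, and $[X_a,X_b]=Y_{a\times b}$.*

*Proof.* The map $M_w$ is skew for $B$ by inspection. We check that it annihilates $\Phi$. On a triple $z_1,z_2,z_3\in E_{\mathbb C}$, this means that the cyclic sum of
$$\operatorname{Re}\bigl(i\langle\bar w\times\bar z_1,z_2\times z_3\rangle\bigr)-2\operatorname{Re}\langle\bar w,z_1\rangle\,\omega(z_2,z_3)$$
vanishes. It does, because
$$\sum_{\rm cyc}\langle\bar w\times\bar z_1,z_2\times z_3\rangle=-2i\sum_{\rm cyc}\langle\bar w,z_1\rangle\,\omega(z_2,z_3).$$
On a triple $(0,1),z_1,z_2$, the condition is
$$2\operatorname{Re}\det(w,z_1,z_2)+\omega(i\bar w\times\bar z_1,z_2)+\omega(z_1,i\bar w\times\bar z_2)=0.$$
Each of the last two terms equals $-\operatorname{Re}\det(w,z_1,z_2)$. Thus $M_w\in\mathfrak g$, and the decomposition follows from $14=8+6$.

Put $c=a\times b$. Direct substitution gives
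$$X_aX_b(z,r)=\bigl(a\times(b\times z)-4\langle b,\operatorname{Re}z\rangle a+2irc,\ -2\operatorname{Re}(i\langle c,\bar z\rangle)-4r\langle a,b\rangle\bigr).$$
Antisymmetrizing in $a,b$ gives
$$\bigl(3c\times z+2c\times\bar z+4irc,\ -4\operatorname{Re}(i\langle c,\bar z\rangle)\bigr)=Y_c(z,r).\qquad\square$$

Under $\mathrm{SO}_0(1,2)$, the algebra $\mathfrak g$ therefore splits into irreducible summands of dimensions $3,5,3,3$. In particular it has no nonzero invariant vector.

Set
$$h=-e_2,\qquad H=L_h,\qquad \ell=e_0+e_1.$$
Then $h\times e_0=e_1$ and $h\times e_1=e_0$. The eigenvalues of $H$ on $V$ are $1,0,-1$, and its $1$-eigenspace is $T=\mathbb C\ell$. Let $T^c$ be the sum of the other two eigenspaces.

Both $X_h$ and $Y_h$ commute with $H$, so they preserve $T$ and $T^c$. We have $X_h(\lambda\ell)=i\bar\lambda\ell$ and $Y_h(\lambda\ell)=(3\lambda+2\bar\lambda)\ell$. In the real basis $(1+i)\ell,\ (1-i)\ell$ of $T$, this reads
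$$X_h|_T=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Y_h|_T=\begin{pmatrix}3&2\\2&3\end{pmatrix}.\tag{2}$$

## 3. The deformation

**Lemma 2.** *Let $\nabla$ be a flat connection over $S$ with semisimple structure group. Suppose its holonomy fixes no nonzero vector in the Lie algebra. Let $\eta_\delta$ be a smooth one-form with values in the adjoint bundle, polynomial in $\delta$, with $\eta_0=0$. If $\nabla+\eta_\delta$ has curvature $O(\delta^n)$, then for small $\delta$ there is a smooth family of flat connections $\nabla+\eta_\delta+O(\delta^n)$.*

*Proof.* By Poincaré duality, the second cohomology of the adjoint bundle vanishes. After choosing auxiliary metrics, $R=d_\nabla^*(d_\nabla d_\nabla^*)^{-1}$ is a bounded right inverse of $d_\nabla$, from $C^{1,1/2}$ two-forms to $C^{2,1/2}$ one-forms.

The curvature of $\nabla+\eta_\delta+R\zeta$ is polynomial in $(\delta,\zeta)$. It vanishes at $(0,0)$, where its derivative in $\zeta$ is the identity. The implicit function theorem gives a smooth family of zeros $\zeta_\delta=O(\delta^n)$. Since $d_\nabla^*R=0$, elliptic regularity shows that the resulting connections are smooth. $\square$

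Write $\mathbb H^2=\{x\in E:\langle x,x\rangle=1,\ x_0>0\}$ and $S=\Gamma\backslash\mathbb H^2$, with $\Gamma\subset\mathrm{SO}_0(1,2)\subset G$. All forms on $\mathbb H^2$ below are $\Gamma$-equivariant.

A unit tangent vector $v$ at $x$ extends to an orthonormal frame $(x,v,n)$ of determinant one. Rotation by a right angle is $Jv=n=-x\times v$.

Choose a nonzero holomorphic quadratic differential on $S$. Its real part corresponds to a trace-free self-adjoint endomorphism $\alpha$ of $T\mathbb H^2$ satisfying the Codazzi equation. Regard $\alpha$ as an $E$-valued one-form. Then $d\alpha=0$: the tangential part of this equation is the Codazzi equation, and the normal part is self-adjointness.

Put $\kappa=-\det\alpha$. This function is nonnegative and not identically zero. Let $\varphi$ be the solution on $S$ of
$$2\varphi-\Delta\varphi=\kappa,\qquad \Delta=\operatorname{div}\operatorname{grad}.$$
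By the strong maximum principle, $\varphi>0$. Define an $E$-valued one-form
$$\beta=(d\varphi\circ J)\,x-\varphi J.$$

Write $\varphi_v=d\varphi(v)$ and $\varphi_n=d\varphi(n)$. Since $J=-x\times dx$ and $v\times n=x$, we have $dJ(v,n)=-2x$. Therefore
$$\begin{aligned}
d(\varphi J)(v,n)&=-\varphi_vv-\varphi_nn-2\varphi x,\\
d\bigl((d\varphi\circ J)x\bigr)(v,n)&=-\varphi_vv-\varphi_nn-(\Delta\varphi)x.
\end{aligned}$$
It follows that
$$d\beta(v,n)=\kappa x=-\alpha(v)\times\alpha(n).$$

By Lemma 1, the connection $d+\delta X_\alpha+\delta^2Y_\beta$ has curvature $O(\delta^3)$. The lattice $\Gamma$ has the same invariant vectors in $\mathfrak g$ as $\mathrm{SO}_0(1,2)$, so Lemma 2 applies. We obtain flat $G$-connections
$$d+\theta_\delta,\qquad\theta_\delta=\delta X_\alpha+\delta^2Y_\beta+O(\delta^3).\tag{3}$$
Let $\rho_\delta:\Gamma\to G$ be the holonomy. We identify parallel sections with $V$ by evaluating at $e_0\in\mathbb H^2$.

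## 4. The representations $\rho_\delta$ are Borel Anosov

Identify $v\in T^1\mathbb H^2$ with the element $g\in\mathrm{SO}_0(1,2)$ whose columns are $(x,v,n)$. Writing sections as $gy$ trivializes the bundle over $T^1S$.

Along a geodesic, $g^{-1}\,dg/dt=H$. Parallel transport along the reversed flow $\psi_t$ is therefore given by
$$y'=Ay,\qquad A=H+g^{-1}\theta_\delta(v)g.$$
We have $g^{-1}\alpha(v)=ah+be_1$ and $g^{-1}\beta(v)=\varphi h+ce_0$ for smooth functions $a,b,c$ on $T^1S$. Hence
$$A=H+\delta X_{ah+be_1}+\delta^2Y_{\varphi h+ce_0}+O(\delta^3).$$
All error terms are uniform on $T^1S$.

**Lemma 3.** *There are continuous maps $\sigma,\tau:T^1S\to E$, continuously differentiable along the flow and independent of $\delta$, with the following property. For $\Sigma=\delta X_\sigma+\delta^2Y_\tau$, the substitution $y=e^\Sigma\tilde y$ gives $\tilde y'=\tilde A\tilde y$, where*
$$\tilde A=H+\delta aX_h+\delta^2mY_h+O(\delta^3)\tag{4}$$
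*and $m$ is a continuous function with $m\ge\min\varphi>0$.*

*Proof.* For continuous $f:T^1S\to\mathbb R$, the equations $u'=u+f$ and $u'=-u+f$ have the respective continuous solutions
$$-\int_0^\infty e^{-t}f\circ\psi_t\,dt,\qquad\int_0^\infty e^{-t}f\circ\psi_{-t}\,dt.$$
The map $h\times\cdot$ has eigenvalues $\pm1$ on $E_1=\operatorname{span}(e_0,e_1)$. Thus $u'=h\times u+f$ has a continuous $E_1$-valued solution for every continuous $E_1$-valued $f$.

Choose $\sigma=pe_0+qe_1$ with $\sigma'=h\times\sigma+be_1$. Explicitly,
$$p'=q,\qquad q'=p+b.\tag{5}$$
The transformed generator is
$$\begin{aligned}
\tilde A&=e^{-\Sigma}Ae^\Sigma-e^{-\Sigma}(e^\Sigma)'\\
&=A+[A,\Sigma]+\tfrac12[[A,\Sigma],\Sigma]-\Sigma'+\tfrac12[\Sigma,\Sigma']+O(\delta^3).
\end{aligned}$$
Its coefficient of $\delta$ is $X_{ah+be_1+h\times\sigma-\sigma'}=aX_h$. By Lemma 1, its coefficient of $\delta^2$ is $Y_w$, where
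$$\begin{aligned}
w&=\varphi h+ce_0+(ah+be_1)\times\sigma+\tfrac12(h\times\sigma-\sigma')\times\sigma+h\times\tau-\tau'\\
&=(\varphi-\tfrac12bp)h+(ce_0+a\,h\times\sigma)+h\times\tau-\tau'.
\end{aligned}$$
Here we used $e_1\times\sigma=-ph$. By (5),
$$-bp=p^2+q^2-(pq)'.$$
Choose an $E_1$-valued $\tau_0$ with $\tau_0'=h\times\tau_0+ce_0+a\,h\times\sigma$, and put $\tau=\tau_0-\tfrac12pq\,h$. Then $w=mh$, with
$$m=\varphi+\tfrac12(p^2+q^2).\qquad\square$$

Parametrize $\partial\mathbb H^2$ by the null vectors $\ell_s=(1,\cos s,\sin s)$, for $s\in\mathbb R/2\pi\mathbb Z$.

**Proposition 4.** *For all sufficiently small $\delta>0$, the representation $\rho_\delta$ is Borel Anosov in $\mathrm{SL}(7,\mathbb R)$. Uniformly in $s$, the limit plane $\xi^2(s)$ is within $O(\delta)$ of $\mathbb C\ell_s$. The limit line $\xi^1(s)$ has a continuous spanning vector*
$$\hat\xi(s)=\lambda(s)\ell_s+O(\delta),\qquad|\lambda(s)|=1,\quad|\arg\lambda(s)|\le\pi/4,\tag{6}$$
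*where $\lambda$ is a continuous function on the circle, depending on $\delta$.*

*Proof.* Use a Euclidean norm for which the eigenspaces of $H$ are orthogonal. Write $\tilde y=y_T+y_c\in T\oplus T^c$. The three explicit terms of (4) preserve this splitting. Hence, for some $C>0$ independent of $\delta$,
$$|y_T|'\ge(1-C\delta)|y_T|-C\delta^3|y_c|,\qquad |y_c|'\le C\delta|y_c|+C\delta^3|y_T|\tag{7}$$
whenever both components are nonzero.

Consider the cone $|y_c|\le2C\delta^3|y_T|$. At a nonzero boundary point,
$$(\log|y_c|)'\le\tfrac12+C\delta<1-C\delta-2C^2\delta^6\le(\log|y_T|)'$$
for small $\delta$. The flow therefore maps this cone strictly into itself. By (D2), there is a dominated splitting $U\oplus U^c$ of index two, and $U$ is the graph over $T$ of a map of norm $O(\delta^3)$. The same argument in backward time shows that $U^c$ is within $O(\delta^3)$ of $T^c$.

Use $y_T$ as a coordinate on $U$. By (2) and (4), the flow on $U$ satisfies
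$$y_T'=\left[I+\delta a\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\delta^2m\begin{pmatrix}3&2\\2&3\end{pmatrix}+O(\delta^3)\right]y_T.\tag{8}$$
Both off-diagonal entries are $2\delta^2m+O(\delta^3)$, so they are positive everywhere for small $\delta$. Thus the flow maps the closed positive quadrant, minus the origin, into its interior. By (D2), $U$ has a dominated splitting of index one whose dominant line meets this quadrant.

By (D1), $\rho_\delta$ is $1$-Anosov and $2$-Anosov. By (G1), it is Borel Anosov.

The positive quadrant is $\{\lambda\ell:|\arg\lambda|\le\pi/4\}$. Span the dominant line by the unique vector with $y_T=\lambda\ell$ in this quadrant and $|\lambda|=1$. The frame at $e_0$ pointing towards $s$ is the rotation $g_s$, and $g_s\ell=\ell_s$. Applying $g_se^\Sigma=g_s+O(\delta)$ and using (D1) gives the remaining assertions. $\square$

## 5. A flag transverse to the limit set

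The map $\hat\xi$ lifts the curve of limit lines to oriented lines. We first compute its transversality type in the sense of [ST].

**Lemma 5.** *For small $\delta>0$, we have $B(\hat\xi(s),\hat\xi(t))>0$ whenever $s\ne t$.*

*Proof.* The pairing is nonzero, since $\xi^1(s)$ is transverse to $\xi^6(t)=\xi^1(t)^\perp$. The space of ordered pairs of distinct points on a circle is connected, so the sign is constant.

The continuous function $\arg\lambda(s)-\arg\lambda(s+\pi)$ is negated by $s\mapsto s+\pi$, so it has a zero. At such a zero, (6) gives $B(\hat\xi(s),\hat\xi(s+\pi))=2+O(\delta)$. $\square$

Put $z_0=e_0+ie_1\in E_{\mathbb C}$. Then $\langle z_0,\bar z_0\rangle=0$.

**Lemma 6.** *For small $\delta>0$, there are $B$-isotropic vectors $z_\delta\in V$ with $B(\hat\xi(s),z_\delta)>0$ for every $s$, such that $z_\delta\to z_0$ as $\delta\to0$.*

*Proof.* Split $V=V_+\oplus V_-$, where $V_+=\mathbb Ce_0\oplus\mathbb R$ and $V_-=\mathbb Ce_1\oplus\mathbb Ce_2$. With the standard Euclidean products on these spaces,
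$$B(y,w)=y_+\cdot w_+-y_-\cdot w_-.$$
Consider the convex set
$$K_\delta=\{u\in V_+:\ B(\hat\xi(s),u+ie_1)>0\text{ for all }s\}.$$
The vector $u+ie_1$ is isotropic exactly when $|u|=1$. So it suffices to find unit vectors $u_\delta\in K_\delta$ tending to $e_0$.

*Step 1: $K_\delta$ contains a unit vector.* Let $D$ be the convex hull of the curve $\hat\xi$. It is compact. By (6), $e_0\cdot y_+>0$ on $D$. Thus
$$N(y)=|y_+|-(ie_1)\cdot y_-$$
is smooth near $D$.

We claim that $N>0$ on $D$. If $y=\hat\xi(s)$, then
$$N(y)=1-\cos s\,\operatorname{Im}\lambda(s)+O(\delta)\ge1-1/\sqrt2+O(\delta)>0.$$
Any other $y\in D$ is a combination, with positive coefficients, of at least two distinct vectors $\hat\xi(s)$. These vectors are isotropic, so Lemma 5 gives $B(y,y)>0$. Hence $|y_+|>|y_-|$, and again $N(y)>0$.

Let $y^*$ minimize $N$ on $D$, and put $u^*=y^*_+/|y^*_+|$. Since $D$ is convex and $N$ is homogeneous of degree one, every $y\in D$ satisfies
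$$B(y,u^*+ie_1)=dN_{y^*}(y)\ge dN_{y^*}(y^*)=N(y^*)>0.$$
Thus $u^*\in K_\delta$.

*Step 2: $K_\delta$ contains a unit vector near $e_0$.* For $1\le R\le2$, equation (6) gives
$$B(\hat\xi(s),Re_0+ie_1)=R\operatorname{Re}\lambda(s)-\cos s\,\operatorname{Im}\lambda(s)+O(\delta)\ge\frac{R-1}{\sqrt2}-C\delta$$
for some constant $C>0$. Taking $R=1+2C\delta$, we get $Re_0\in K_\delta$.

Follow the segment from $Re_0$ to $u^*$, and let $u_\delta$ be its first point of norm one. By convexity, $u_\delta\in K_\delta$. The segment reaches this point from outside the unit ball, so
$$u_\delta\cdot(u_\delta-Re_0)\le0.$$
Thus $u_\delta\cdot e_0\ge1/R$, and $u_\delta\to e_0$. Set $z_\delta=u_\delta+ie_1$. $\square$

**Proof of Theorem A for $d=7$.** By (G3), $\mathbb Rz_0\subset\mathbb Cz_0$ extends to a $G$-flag $F_0$. Since $G$ acts transitively on isotropic lines, there are $k_\delta\in G$ with $k_\delta\to1$ and $k_\delta(\mathbb Rz_0)=\mathbb Rz_\delta$. Put $F_\delta=k_\delta F_0$.

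By Lemma 6, $B$ pairs the line of $F_\delta$ nondegenerately with every $\xi^1(s)$.

For the planes, observe that
$$\langle\ell_s,\bar z_0\rangle=1+i\cos s\ne0.$$
So $B$ pairs $\mathbb C\ell_s$ and $\mathbb Cz_0$ nondegenerately for every $s$. By compactness and Proposition 4, it pairs $\xi^2(s)$ nondegenerately with the plane of $F_\delta$ for every $s$, once $\delta$ is small.

By (G2), the $G$-flag $F_\delta$ is transverse to every limit flag of $\rho_\delta$. $\square$

## 6. Dimension fifteen

This section is not needed for the counterexample in dimension seven.

Let $W=\mathfrak g\oplus\mathbb Re$. Give it the form $Q$ equal to the Killing form on $\mathfrak g$, with $e\perp\mathfrak g$ and $Q(e,e)=-1$. For $u\in\mathfrak g$, define $Z_u\in\mathfrak{so}(W)$ by
$$Z_ue=u,\qquad Z_uy=Q(u,y)e\quad(y\in\mathfrak g).$$
We will deform $\operatorname{Ad}\rho_\delta\oplus1$ in the direction $Z_{\partial_\delta\theta_\delta}$.

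**Lemma 7.** *For small $\delta>0$, the group $\rho_\delta(\Gamma)$ fixes no nonzero vector in $\mathfrak{so}(W)$.*

*Proof.* The module $\mathfrak{so}(W)\cong\Lambda^2\mathfrak g\oplus\mathfrak g$ has no nonzero $G$-invariant vector.

Suppose the lemma fails along a sequence $\delta\to0$. Then there are equivariant maps $w_\delta:\mathbb H^2\to\mathfrak{so}(W)$ with $dw_\delta=-\theta_\delta\cdot w_\delta$ and $|w_\delta(e_0)|=1$. A subsequence converges locally uniformly to a constant $w\ne0$. This vector is fixed by $\Gamma$, and hence by $\mathrm{SO}_0(1,2)$. By (3), the exact forms $-d(w_\delta/\delta)$ converge uniformly over $S$ to $X_\alpha\cdot w$.

If the equivariant map $a\mapsto X_a\cdot w$ were nonzero, it would have an equivariant left inverse. Then $\alpha$ would be a uniform limit of exact forms. This contradicts Stokes' theorem, because $\alpha\circ J$ is also closed and
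$$\int_S\langle\alpha\wedge(\alpha\circ J)\rangle=2\int_S\kappa>0.$$

Thus all $L_a$ and $X_a$ annihilate $w$. By Lemma 1, so do all $M_z$ with $z\in E_{\mathbb C}$. These generate an ideal of the simple algebra $\mathfrak g$, hence all of $\mathfrak g$. So $w$ is $G$-invariant, a contradiction. $\square$

**Proof of Theorem A for $d=15$.** Fix a small $\delta>0$. Differentiating the flatness equation shows that $\partial_\delta\theta_\delta$ is closed for $d+\operatorname{ad}\theta_\delta$. Lemmas 2 and 7 therefore give flat $\mathrm{SO}(W)$-connections
$$d+\operatorname{ad}\theta_\delta+\varepsilon Z_{\partial_\delta\theta_\delta}+O(\varepsilon^2).$$
Denote their holonomies by $\varrho_\varepsilon$. In estimates involving $\varepsilon$, constants may depend on $\delta$.

*Step 1: the generator.* Put $\zeta=e^{-\Sigma}\partial_\delta e^\Sigma$. Then
$$\partial_\delta\tilde A=\operatorname{Ad}(e^{-\Sigma})\partial_\delta A+[\tilde A,\zeta]-\zeta'.$$
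After the change of trivialization $\operatorname{Ad}(e^\Sigma)\exp(\varepsilon Z_\zeta)$, the generator of the flow on $W$ is therefore
$$\operatorname{ad}\tilde A+\varepsilon Z_u+O(\varepsilon^2),\qquad u=\partial_\delta\tilde A=aX_h+2\delta mY_h+O(\delta^2).\tag{9}$$

*Step 2: the splitting at $\varepsilon=0$.* The two limit flags at the ends of a geodesic split the adjoint bundle into twelve root lines and a Cartan subbundle. The latter is canonically identified with $\mathfrak a$, with trivial flow.

In the notation of (1), the positive roots are
$$\nu,\quad\mu-\nu,\quad\mu,\quad\mu+\nu,\quad\mu+2\nu,\quad2\mu+\nu.\tag{10}$$
By (8), the exponential growth rate corresponding to $\mu$ is $1+O(\delta)$. The rate corresponding to $\nu$ is $O(\delta)$, and it is uniformly positive by Proposition 4. So each root in (10) dominates the preceding one.

Thus $W$ has a dominated splitting into six lines, the middle bundle $W_0=\mathfrak a\oplus\mathbb Re$, and six more lines. By (D3), it persists for small $\varepsilon$.

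*Step 3: the middle bundle.* The perturbed middle bundle is the graph over $W_0$ of a map of norm $o(1)$ as $\varepsilon\to0$. By (9), the flow on it, projected to $W_0$, satisfies
$$y'=\varepsilon\,(Z_{u_0}+o(1))\,y,\tag{11}$$
where $u_0$ is the $\mathfrak a$-component of $u$.

Let $\Pi$ be the projection of $V$ onto $U$ along $U^c$. It is within $O(\delta^3)$ of the projection onto $T$ along $T^c$. By (2) and (9),
$$(2\mu+\nu)(u_0)=\operatorname{tr}(\Pi u)=12\delta m+O(\delta^2)>0.$$
Choose an orthonormal basis $h_1,h_2$ of $\mathfrak a$ such that $Q(h_1,\cdot)$ is a positive multiple of $2\mu+\nu$. Then $u_0=c_1h_1+c_2h_2$, with $c_1,c_2$ bounded and $\min c_1>0$.

In the basis $e+h_2,\ h_1,\ e-h_2$ of $W_0$,
$$Z_{u_0}=\begin{pmatrix}c_2&c_1/2&0\\c_1&0&c_1\\0&c_1/2&-c_2\end{pmatrix}.$$
Without the error term, the time-$1/\varepsilon$ map of (11) has all entries bounded below by a positive constant independent of $\varepsilon$ and of the orbit. By Gronwall's inequality, the error term changes this map by $o(1)$.

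By (D2), for small $\varepsilon>0$ the middle bundle has a dominant line, whose projection meets the closed positive octant $\mathcal O$ of this basis. Hence $\varrho_\varepsilon$ is $k$-Anosov for $1\le k\le7$. Since $k$-Anosov and $(15-k)$-Anosov are equivalent, it is Borel Anosov.

*Step 4: the transverse flag.* A $G$-flag $F$ determines a Borel subalgebra with nilradical $\mathfrak n$. Adding root spaces in the reverse of the order (10) gives a complete flag of $\mathfrak n$, invariant under the Borel subgroup. In $W$, the subspace $\mathfrak n$ is isotropic, and $\mathfrak n^\perp/\mathfrak n$ is canonically $W_0$.

A nonzero isotropic $w\in W_0$ extends this flag by a seventh isotropic subspace. Adding orthogonal complements gives a complete flag $F[w]$ of $W$.

The longest Weyl element acts on $\mathfrak a$ by $-1$. So if $F_1,F_2$ are transverse $G$-flags, then $F_1[w]$ and $F_2[e+h_1]$ are transverse exactly when $Q(w,e-h_1)\ne0$. The functional $Q(\cdot,e-h_1)$ equals $-1$ on each of our three basis vectors. It is therefore nonzero on $\mathcal O\setminus\{0\}$.

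By Section 5, $F_\delta[e+h_1]$ is thus transverse to every flag in the compact set
$$\{\xi(s)[w]:\ s\in\mathbb R/2\pi\mathbb Z,\ \ w\in\mathcal O\setminus\{0\},\ \ Q(w,w)=0\}.$$
By Steps 2 and 3, the limit set of $\varrho_\varepsilon$ lies in any prescribed neighbourhood of this set once $\varepsilon$ is small. Transversality is open, so the theorem follows. $\square$

## 7. Free products

Let $G'$ be $G$ or $\mathrm{SL}(15,\mathbb R)$, and let $\mathcal F$ be its full flag manifold. We use the Borel case of the combination theorem of Dey–Kapovich.

**Theorem** ([DK]). *Let $K_1,K_2\subset\mathcal F$ be compact sets with nonempty interior, with every flag of $K_1$ transverse to every flag of $K_2$. Let $\Gamma_1,\Gamma_2\subset G'$ be Borel Anosov. Suppose that $\gamma_1K_2\subset\operatorname{int}K_1$ and $\gamma_2K_1\subset\operatorname{int}K_2$ for all nontrivial $\gamma_i\in\Gamma_i$. Then $\langle\Gamma_1,\Gamma_2\rangle$ is Borel Anosov and is naturally isomorphic to $\Gamma_1*\Gamma_2$.*

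We also use two standard properties of a Borel Anosov subgroup with limit set $\Lambda$ [GW, KLP]. Its elements of infinite order are loxodromic. If $K$ is a compact set of flags transverse to all of $\Lambda$, then all but finitely many translates of $K$ lie in any given neighbourhood of $\Lambda$.

**Proof of Theorem B.** Take a representation from Theorem A. Its kernel is finite, hence trivial, so we identify $\Gamma$ with its image in $G'$. The set $\Omega\subset\mathcal F$ of flags transverse to its whole limit set $\Lambda$ is open, and it is nonempty by Sections 5 and 6.

For $\gamma\ne1$, we claim that the flags $F$ transverse to $\gamma F$ form an open dense set. This is a Zariski open condition, so one example suffices. Let $F_\pm$ be the attracting and repelling flags of $\gamma$, and let $N^-$ be the unipotent radical of the stabilizer of $F_-$. Conjugation by $\gamma$ contracts $N^-$, so $n\mapsto n^{-1}\gamma n\gamma^{-1}$ is a bijection of $N^-$. Since $N^-F_+$ is open, we can choose $n$ such that $n^{-1}\gamma n\gamma^{-1}F_+$ is transverse to $F_+$. Then $F=nF_+$ is an example.

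By Baire's theorem, some $F\in\Omega$ is transverse to $\gamma F$ for every $\gamma\ne1$. Choose mutually transverse compact neighbourhoods $K$ of $F$ and $K_0$ of $\Lambda$. Only finitely many nontrivial elements $\gamma_1,\dots,\gamma_r$ fail to map $K$ into $\operatorname{int}K_0$. Shrink $K$ so that it is transverse to each $\gamma_jK$. Put
$$K_1=K_0\cup\bigcup_j\gamma_jK,$$
and let $K_2\subset\operatorname{int}K$ be a compact neighbourhood of $F$. Then $K_1$ and $K_2$ are mutually transverse, and $\gamma K_2\subset\operatorname{int}K_1$ for all $\gamma\ne1$.

Choose a loxodromic $t\in G'$ whose attracting and repelling flags lie in $\operatorname{int}K_2$. After replacing $t$ by a power, we have $t^jK_1\subset\operatorname{int}K_2$ for all $j\ne0$. The combination theorem shows that
$$\langle\Gamma,t\rangle\cong\Gamma*\mathbb Z$$
is Borel Anosov in $G'$. When $G'=G$, it is Borel Anosov in $\mathrm{SL}(7,\mathbb R)$ by (G1).

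Finally, take $S$ of genus two. The group $\Gamma*\langle t\rangle$ has the index-$n$ subgroup
$$\Gamma*t\Gamma t^{-1}*\cdots*t^{n-1}\Gamma t^{1-n}*\langle t^n\rangle.$$
Each surface factor contains an undistorted infinite cyclic subgroup, and finite-index surface subgroups of every genus at least two. A free product of such subgroups, one from each surface factor, is undistorted in $\Gamma*\langle t\rangle$. The singular value inequalities defining the Borel Anosov property pass to undistorted subgroups. This gives all the free products in the statement. $\square$
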